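\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\curl}{curl}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\bu}{\boldsymbol u}
\newcommand{\bU}{\boldsymbol U}
\newcommand{\bn}{\boldsymbol n}
\newcommand{\be}{\boldsymbol e}
\newcommand{\bq}{\boldsymbol q}
\newcommand{\bE}{\boldsymbol E}
\newcommand{\bw}{\boldsymbol w}
\newcommand{\br}{\boldsymbol r}
\newcommand{\bff}{\boldsymbol f}
\newcommand{\D}{\mathsf D}
\newcommand{\y}{\mathsf y}
\newcommand{\cT}{\mathcal T}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
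\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}

\title[Blow-up near the inflow boundary]{Finite-time blow-up near the inflow boundary for the unforced two-dimensional Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the two-dimensional incompressible Euler equations in a periodic channel, with the velocity prescribed on the inflow boundary and its normal component prescribed on the outflow boundary. We show that a smooth solution can blow up in finite time, with no external force. The initial datum is a smooth shear flow, the suction is constant, and the fluid is injected perpendicularly to the wall at a smooth speed that is arbitrarily close to a constant. The velocity itself becomes unbounded. Thus the question of global regularity for the planar inflow/outflow problem has a negative answer.
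\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the lifespan of a planar ideal fluid that is pumped through a domain. Between impermeable walls the vorticity is only transported, and smooth solutions exist for all time. When fluid is injected with a prescribed velocity, the wall creates vorticity at a rate set by the unknown pressure gradient, and the classical argument no longer applies. In this paper we show that its conclusion fails as well.

Let $\Omega=\mathbb T\times(0,1)$, where $\mathbb T=\mathbb R/2\pi\mathbb Z$, with inflow boundary $\Gamma^+=\{y=0\}$, outflow boundary $\Gamma^-=\{y=1\}$ and outer normal $\bn$. Given $\bU$ with $\bU\cdot\bn<0$ on $\Gamma^+$, $\bU\cdot\bn>0$ on $\Gamma^-$ and zero total flux, we consider
\begin{align}\label{eq:euler}
\begin{cases}
\partial_t\bu+(\bu\cdot\nabla)\bu+\nabla p=\boldsymbol 0,\quad \operatorname{div}\bu=0&\text{in }(0,T)\times\Omega\\
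\bu|_{t=0}=\bu^0&\text{in }\Omega\\
\bu=\bU&\text{on }(0,T)\times\Gamma^+\\
\bu\cdot\bn=\bU\cdot\bn&\text{on }(0,T)\times\Gamma^-.
\end{cases}
\end{align}
This is the inviscid model for Navier--Stokes flows with injection and suction. Results on the vanishing viscosity limit in that setting \cite{TW,MWW}, and the bounds on energy dissipation of Yang, Martinez, Mazzucato and Vasseur \cite{YMMV}, hold as long as \eqref{eq:euler} has a regular solution.

Local well-posedness of \eqref{eq:euler} is due to Kazhikhov \cite{AKM}, and Gie, Kelliher and Mazzucato \cite{GKM} extended it to higher regularity. In two dimensions, global solutions are known under other boundary conditions. Yudovich \cite{Yud} prescribes the incoming vorticity, and Chemetov and Antontsev \cite{CA} impose a Navier condition. Kukavica, O\.za\'nski and Sammartino \cite{KOS} prescribe only the normal velocity, which is analytic and decays rapidly in time. Whether smooth planar solutions of \eqref{eq:euler} are global is recorded as an open problem in \cite{CA,GKM}; see also the introduction of \cite{YMMV}. Our main result settles it.

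\begin{theorem}\label{thm:main}
Let $r\in\mathbb N$ and $\delta>0$. There exist $T,c>0$, $u_0\in C_c^\infty(0,1)$ and $U\in C^\infty([0,\infty)\times\mathbb T)$, with $U(t,\cdot)$ of mean one and $\|U-1\|_{C^r}\le\delta$, such that \eqref{eq:euler} with
\[
\bu^0=(u_0(y),1),\qquad \bU=U\be_2\ \text{ on }\Gamma^+,\qquad \bU=\be_2\ \text{ on }\Gamma^-
\]
has a solution $\bu\in C^\infty([0,T)\times\bar\Omega)$ satisfying
\[
\lim_{t\to T}\frac{\log\|\bu(t)\|_{L^\infty(\Omega)}}{\sqrt{|\log(T-t)|}}=c.
\]
In particular, this problem has no $C^1$ solution on $[0,T]$.
\end{theorem}

The solution carries a stack of thin jets parallel to $\Gamma^+$, of widely separated widths. At each stage the outermost of $m$ active jets undergoes a Kelvin--Helmholtz instability, up to a small relative amplitude $a$. The resulting wall pressure multiplies the velocity of the inner jets by $1+a$. It also deflects the incoming fluid and so creates a new innermost jet, which is $a$ times as fast as the unstable one. This jet is amplified $m-1$ times before its own turn comes. If $a(1+a)^{m-1}=2$, the velocity doubles every $m$ stages. The shape of the jets is preserved because we choose the unstable wave by a Runge-type approximation argument.

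Such a cascade is violently unstable, and the main difficulty is to realize it without a force. We integrate the equations across the jets toward the wall, as a Cauchy problem in the normal variable. This replaces an exponentially small error in the equations by an exponentially small change in the injection speed, and requires no spectral information on the thin jets.

Cascades of layers that amplify one another were developed by C\'ordoba and Mart\'inez-Zoroa \cite{CM}. They have led to blow-up for the unforced three-dimensional Euler equations \cite{OAI,ABC,Zhe}, and for forced planar flows of variable density \cite{CLM}. The stretching or baroclinic generation of vorticity used there is absent in \eqref{eq:euler}. We also borrow the coordinates of Zakharov and Brenier \cite{Zak,Bre}, approximate solutions built on unstable modes \cite{Gre}, analytic weights for vortex sheets \cite{DR}, Cauchy--Kowalevski estimates \cite{Nir}, and the use of a sideways Cauchy problem to produce a boundary control \cite{LMR}.

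\begin{remark}
The assumption in \cite{TW,MWW,YMMV} that a regular Euler solution exists on $[0,T]$ therefore cannot be dropped in two dimensions. One may also start from the uniform flow $\be_2$. Indeed, $(u_0(y-t),1)$ solves \eqref{eq:euler} for $-1\le t\le0$ with inflow velocity $(u_0(-t),1)$.
\end{remark}

\begin{remark}
The small oscillations of $U$ are essential to the proof. We do not know whether blow-up occurs for $U\equiv1$, and we make no claim about its stability.
\end{remark}

The paper is organized as follows. In Section~\ref{sec:prelim} we introduce the coordinates and state the induction step. In Section~\ref{sec:wave} we construct one unstable wave as an approximate solution, and in Section~\ref{sec:exact} we correct it to an exact one. In Section~\ref{sec:amplify} we compute its effect on the jets. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}. Two lemmas on shear flows are deferred to Appendix~\ref{app:shear}.

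\section{Preliminaries}\label{sec:prelim}

We translate time so that blow-up occurs at $t=0$. We fix an even cutoff $\chi$ of Gevrey class $3/2$, with $0\le\chi\le1$, $\chi=1$ on $[-1,1]$ and $\chi=0$ outside $[-2,2]$. Unless stated otherwise, \emph{every norm $N$ is summed over time derivatives}: it stands for $\sum_{l\ge0}\varrho^l(l!)^{-2}N(\partial_\tau^lf)$, where $\tau$ is the rescaled time and the Gevrey radius is $\varrho=1$. Product estimates for $N$ pass to these sums by Leibniz's rule.

\subsection{Material lines as coordinates}

Near $\Gamma^+$ we use as coordinate lines $y=Y(t,x,z)$ the curves formed by the particles injected at time $t-z$. Set $\D=\partial_t+\partial_z$, $\nabla=(\partial_x,\partial_z)$ and $\chi_*(z)=\chi(3z)$. A \emph{state} is a triple $(\tilde Y,\psi,\pi)$ of real functions on $[-T,0]\times\mathbb T\times[0,1]$. It determines
\begin{gather*}
Y=\chi_*\tilde Y+(1-\chi_*)z,\quad h=Y_z>0,\quad \zeta=Y_x,\quad u=\psi_z/h,\quad v=u\zeta-\psi_x,\\
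\bq=(u+\zeta v,\;hv),\qquad \bE=\big(\tfrac12u^2+u\zeta v-\tfrac12v^2,\;huv\big).
\end{gather*}
We call the state a \emph{solution} if $\tilde Y$, $\nabla\tilde Y$, $\nabla\psi$, $\nabla\pi$ and all their $(t,x)$-derivatives are continuous, and
\begin{equation}\label{eq:state}
\begin{gathered}
\D\tilde Y+\psi_x=1,\qquad \D(\bq+\nabla\pi)+\partial_x\bE=\boldsymbol0,\\
\tilde Y=u=0\ \text{ at }z=0,\qquad \psi_x=0\ \text{ at }z=1.
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:state}
Let $T\le1/8$, and consider a solution which near $t=-T$ is independent of $x$, with $u$ supported in $z\le1/8$. Then $\bu(t,x,Y)=(u,1+v)$ defines a smooth solution of \eqref{eq:euler}, with $\bU=U\be_2$ on $\Gamma^+$, where $U=1-\psi_x|_{z=0}$, and $\bU=\be_2$ on $\Gamma^-$.
\end{lemma}

\begin{proof}
The system expresses the $z$-derivatives of $\tilde Y$, $\psi$, $\pi$ and $\bq+\nabla\pi$ through these functions and their $(t,x)$-derivatives. Hence the state is smooth. The field $(u,v)$ is divergence free, since $hu_x-\zeta u_z+v_z=0$. This identity gives $\curl\bE=u\curl\bq$, and so $\D\curl\bq+\partial_x(u\curl\bq)=0$. Since $\curl\bq$ is $h$ times the vorticity, the flow is irrotational for $z\ge1/4$.

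For $z\le1/3$, the operator $D_t=\D+u\partial_x$ satisfies $D_tY=1+v$, so it is the material derivative. Moreover $\D h+(hu)_x=0$, whence $\D\bq+\partial_x\bE=(D_tu+\zeta D_tv,\,hD_tv)$. Thus the Euler equations hold there with $p=\D\pi$. The acceleration is curl free in $\Omega$ and is a gradient near $\Gamma^+$, so it is a gradient in $\Omega$.
\end{proof}

\subsection{The unstable jet}

Let $b\in L^\infty(0,\infty)$ be real and let $k\ne0$. Set $\cT_0=ik\int_{-\infty}^\tau$ and $\cQ_b=(1+b\cT_0)^2$. The linearization of \eqref{eq:state} at the shear flow $b(\y)$ will lead to
\begin{equation}\label{eq:model}
\phi'+ik\cQ_b^{-1}\pi=F_1,\qquad \pi'-ik\cQ_b\phi=F_2,\qquad \phi|_{\y=0}=0,
\end{equation}
where $'=\partial_\y$. A \emph{mode} of $b$ is a homogeneous solution $(\phi,\pi)(\y)e^{-ikc\tau}$ with $k>0$ and $\Im c>0$, which decays in $\y$ and is normalized by $ik\pi(0)=-1$.

\begin{lemma}\label{lem:design}
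There are $\eta_0>0$ and a function $b_*\ge0$ of Gevrey class $3/2$, supported in $[\frac12,5]$ and with $\max b_*=1$, with the following property. For every $\eta_1>0$ there are $k_0,C>0$ such that each $b$ with $\|b-b_*\|_{L^\infty}\le\eta_0$ has at most $C$ modes $(k_l,c_l,\phi_l,\pi_l)$ and coefficients $\alpha_l\in\mathbb C$ satisfying
\[
k_l\in k_0\mathbb Z\cap[10,C],\quad \Im c_l\ge\tfrac25,\quad |c_l|\le1,\quad |\phi_l|+|\pi_l|\le Ce^{-\y},\quad|\alpha_l|\le C,
\]
for which the functions
\[
f(w)=\Re\sum_l\frac{\alpha_lc_l}{c_l-w},\qquad \tilde f(\sigma)=\Re\sum_l\alpha_l\big(1-e^{ik_lc_l\sigma}\big)
\]
obey $f(0)=0$, $f'(0)=1$, $|f''|\le\eta_1$ on $[-3,3]$, and $|\tilde f-b_*|\le\eta_1$ on $[0,\infty)$.
\end{lemma}

The function $f$ will describe the amplification of the inner jets, and $\tilde f$ the profile of the new one.

\begin{lemma}\label{lem:inverse}
There are a constant $C_*$ and an even function $\omega$, with $\omega(0)=1$ and $1\le\omega(k)-|k|/8\le2$, such that for every $k\ne0$ the system \eqref{eq:model} with $b=b_*$ has a linear solution operator on $\tau\le0$ satisfying
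\[
|k|\,\|(\phi,\pi)\|_k\le C_*\|(F_1,F_2)\|_k,\qquad \|F\|_k=\sup_{\tau\le0,\ \y>0}e^{-\omega(k)\tau}|F|.
\]
\end{lemma}

Any such $\omega$ is subadditive, and $\omega(k_l)\le k_l\Im c_l$ for the modes above.

\subsection{The induction}

We fix a large absolute constant $\beta$. We then choose, in this order, a small $\eta\le\eta_0$, a much smaller $\eta_1$, a large integer $m$, and a large integer $j_0$. The letter $C_0$ denotes absolute constants. The letter $C$ denotes constants that may depend on $b_*,\beta,\eta,\eta_1$, but not on $m$, $j_0$ or $j$. Define $a$, $J$ and $\gamma$ by
\[
J=1+a,\qquad aJ^{m-1}=2,\qquad \gamma=2^{1/m}.
\]
Then $a\sim m^{-1}\log m$, so $\gamma\le1+a/2$ and $ma^{4/3}\le\eta_1$. The velocity, length and time scales of stage $j$ are
\[
W_j=\gamma^j,\qquad \lambda_j=e^{-Aj^2+Bj},\qquad s_j=\lambda_j/W_j,
\]
where $A=(\log\gamma)/(2m)$ and $B=Am+(1-1/m)\log J$. We round $\lambda_j$ so that $k_0/\lambda_j$ is an integer. Then
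\begin{equation}\label{eq:scales}
W_j=aJ^{m-1}W_{j-m},\qquad \lambda_j=(1+o(1))J^{m-1}s_{j-m}.
\end{equation}
With $\kappa=e^{-Aj}$, the ratios $\lambda_j/\lambda_{j-1}$ and $s_j/s_{j-1}$ are comparable to $\kappa^2$, and $1/W_j=\kappa^{2m}$. A quantity is \emph{tiny} if it is $O(j^N\kappa)$. Here and below, $N$ and the constants implied in expressions involving $\kappa$ may depend on $m$.

The $i$th jet occupies the block $B_i=[\sqrt{s_is_{i+1}},\sqrt{s_is_{i-1}}]$ of values of $z$. We say that a solution satisfies $(\mathrm H_j)$ if the following hold for $-s_j/4\le t\le0$.
\begin{itemize}
\item[(H1)] The functions $u/W_j$, $v/W_j$, $\nabla\pi/W_j$, $\zeta$, $h$ and $s_j\D h$ are holomorphic in $|\Im x|<\lambda_j/2$. Their sup norms there, with Gevrey radius $\frac12$ in $\tau=t/s_j$, are at most $j^2$.
\item[(H2)] For real $(t,x)$ there are numbers $d_i=d_i(t,x)\in[0,\frac32W_j]$, $j_0-m<i\le j$, such that pointwise in $z$
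\begin{gather*}
\tfrac12+\tfrac1j\le h\le2J^m-\tfrac1j,\qquad|U-1|\le\eta_1-\tfrac1j,\\
|\zeta|+W_j^{-1}|v|+W_j^{-1}\Big|u-\sum_id_ib_*(z/s_i)\Big|\le\eta-\tfrac1j.
\end{gather*}
\item[(H3)] At $t=x=0$, for $0\le l<m$, $i=j-l$ and $z\in B_i$,
\[
\Big|\frac{u}{aW_iJ^l}-b_*(z/s_i)\Big|+\Big|\log\frac h{J^l}\Big|\le e_l:=C_1\eta_1+\sum_{n=1}^l\Big(C_1\eta_1a(\gamma/J)^{m-n}+a^{4/3}\Big).
\]
\end{itemize}
Here $C_1\geq1$ is an absolute constant, fixed in Section~\ref{sec:amplify}. Since $a/(1-\gamma/J)\le3$, we have $e_l\le5C_1\eta_1$.

\begin{proposition}\label{prop:step}
Let $j>j_0$ and let $S_{j-1}$ be a solution satisfying $(\mathrm H_{j-1})$. Then there is a solution $S_j$ satisfying $(\mathrm H_j)$ and equal to $S_{j-1}$ for $t\le-2j^3s_j$, such that
\begin{gather}
W_j/2\le\|(u,v)(t)\|_{L^\infty}\le3W_j\qquad\text{for }-2j^3s_j\le t\le0,\label{eq:size}\\
\|U_j-U_{j-1}\|_{C^r}\le C_rW_js_j^{-r}e^{-j^3/2}\qquad\text{for all }r.\label{eq:flat}
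\end{gather}
\end{proposition}

The proof occupies the next three sections.

\section{Growth of a wave near the inflow boundary}\label{sec:wave}

\subsection{The equation for the increment}

We fix $j$ and drop it from the notation. We measure time in units of $s$ (so $t=s\tau$), lengths in units of $\lambda$, velocities in units of $W$, and $\psi,\pi$ in units of $\lambda W$. Then $\D=\partial_\tau+\eps\partial_z$ with $\eps=1/W$. The block $B_{j-m}$ becomes an interval $[z_0,R]$ with $z_0\asymp\kappa$ and $R\asymp\kappa^{-1}$. We put $\Lambda=j^3$, and mark the quantities of $S_{j-1}$ by a superscript $0$.

By (H1) and Cauchy's estimate, for $|\tau|\le8\Lambda$ and $|\Im x|\le R$ the $\tau$- and $x$-derivatives of $u^0,v^0,\zeta^0,h^0,\nabla\pi^0$ are $O(j^N\kappa^2)$, and so is $\eps h^0_z$. Integrating $\zeta_z=h_x$ and $\psi_{xz}=(hu)_x$ from the wall gives $|\zeta^0|+|v^0|\le j^N\kappa^2(1+z)$. By \eqref{eq:state}, $\eps\partial_z(q_1^0+\pi^0_x)$ is also $O(j^N\kappa^2)$. Therefore
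\begin{equation}\label{eq:drift}
|u^0(z)-u^0(z')|\le j^N\big(\kappa+\kappa^2|z-z'|/\eps\big)\qquad\text{for }z,z'\le R.
\end{equation}
In particular, $u^0$ is tiny for $z\lesssim\eps/\kappa$. We freeze the background by setting
\[
h_0(z)=h^0(0,0,z),\qquad \y=\int_0^zh_0,\qquad b(z)=\chi(2z/R)\,u^0(0,0,z).
\]
By (H3) and \eqref{eq:scales}, if $\eta_1$ is small relative to $\eta$, then
\begin{equation}\label{eq:head}
|b|\le2,\qquad |b-b_*(\y)|\le\eta\quad\text{for }z\ge z_0.
\end{equation}
In this section we work on $\tau\le0$. We replace each of $f=u^0,\zeta^0,\psi_x^0,h^0$ by $\chi(\tau/4\Lambda)f+(1-\chi(\tau/4\Lambda))f|_{\tau=0}$, which changes nothing for $|\tau|\le4\Lambda$. Define
\[
If=\int_0^{z/\eps}f(\tau-\sigma,x,z-\eps\sigma)\,d\sigma,\qquad \cT=I\partial_x,\qquad \cW f=f(\tau-z/\eps,x,0).
\]
Thus $\D I=1$ and $\D\cW=0$. An \emph{increment} is a pair $(\phi,\pi)$, with $\phi_x=0$ on $\Gamma^-$, that is added to $(\psi^0,\pi^0)$. At the same time we add $\xi=-I\phi_x$ to $\tilde Y^0$, which preserves the first equation in \eqref{eq:state} and the condition $\tilde Y|_{z=0}=0$. We have
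\begin{equation}\label{eq:xi}
\xi_x=-\cT\phi_x,\qquad \xi_z=-\cT\phi_z-\eps^{-1}\cW\phi_x.
\end{equation}
Write $\partial_y=(h^0)^{-1}\partial_z$, $\bw=(\phi_x,\phi_y,\pi_x,\pi_y)$ and $g=\delta h/h^0$, where $\delta$ denotes the change in a quantity. Then $u=(u^0+\phi_y)/(1+g)$ and $v=u\zeta-\psi_x^0-\phi_x$. Set
\[
\cF(\bw)=\Big(\delta q_1+\cT\delta E_1+\pi_x-\cW\pi_x,\ \ \frac{\delta q_2+\cT\delta E_2+\pi_z}{h^0}\Big).
\]
If the increment vanishes for $\tau\le-2\Lambda$ and $\cF(\bw)=0$, then the new state satisfies \eqref{eq:state}. To see this, apply $\D$, and note that $\cF_1=\delta u$ at $z=0$.

Suppose that $\phi=0$ at $z=0$. If we neglect $\zeta^0$, $v^0$, $1-\chi_*$ and the commutator of $\cT$ with $h^0$, the linear part $\cL$ of $\cF$ becomes
\begin{equation}\label{eq:lin}
\big(\cQ\phi_y+\pi_x-\cW\pi_x,\ \ \pi_y-\cQ\phi_x\big),\qquad \cQ=(1+\cT u^0)(1+u^0\cT).
\end{equation}
The factors of $\cQ$ are inverted by transport equations with zero data at $z=0$:
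\begin{equation}\label{eq:transport}
\begin{aligned}
(1+u\cT)^{-1}f&=f-uG,&\D G+\partial_x(uG)&=f_x,\\
(1+\cT u)^{-1}f&=f-G,&\D G+\partial_x(uG)&=(uf)_x.
\end{aligned}
\end{equation}
We shall also need the Helmholtz decomposition in these coordinates.

\begin{lemma}\label{lem:hodge}
Let $Z=0$ or $Z=\zeta^0$. The system
\[
\phi_y+Z(Z\phi_y-\phi_x)+\pi_x=F_1,\qquad Z\phi_y-\phi_x+\pi_y=F_2,
\]
with $\phi=0$ on $\Gamma^+$ and $\phi_x=0$ on $\Gamma^-$, has a solution with $\|\bw\|\le C_0\|F\|$ in $L^2(|h^0|\,dx\,dz)$, for each fixed $\tau$ and $|\Im x|\le R$. The solution is holomorphic in $x$ if $F$ is.
\end{lemma}

\begin{proof}
Pair $(F_1,h^0F_2)$ with $(\varphi_z,-\varphi_x)$, where $\varphi$ satisfies the same boundary conditions as $\phi$. This eliminates $\pi$ and leaves, for real $x$, the quadratic form $\int h^0(\phi_y^2+(Z\phi_y-\phi_x)^2)$. Complex shifts of $x$ change the coefficients by tiny amounts. The Lax--Milgram theorem gives a unique $\phi$, holomorphic in the shift. The remainder is orthogonal to all fields $(\varphi_z,-\varphi_x)$, so it is a gradient. The commutators with $\partial_\tau$ are tiny and are absorbed in the partial sums of the Gevrey series.
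\end{proof}

\subsection{Near and far functions}

Let $\frac12\le\rho\le1$ and $\rho_0=4\beta+12$. A \emph{near} function is a series $f=\sum_{k\in k_0\mathbb Z}f_k(\tau,X,z)e^{ik\theta}$, evaluated at $\theta=X=x$, so that $\partial_x=\partial_\theta+\partial_X$. A \emph{far} function depends only on $(\tau,X,z)$. Both are continuous in $z$ and holomorphic in $|\Im X|<\rho R$. Their norms are
\begin{align*}
\|f\|^{\rm n}_\rho&=\sum_k\sup\,e^{\rho(\rho_0|k|+|\Re X|/R+z/j)-\omega(k)\tau}|f_k|,\\
\|f\|^{\rm f}_\rho&=\sup_{\tau,\,\Im X}e^{-\tau}\big(\|f\|_{L^\infty}+R^{-1}\|f\|_{L^2}\big),
\end{align*}
where $|\Re X|$ is the distance to $0$ on the circle. Both spaces are algebras, and the product of a near and a far function is near. We represent unknowns and residuals as sums of a near and a far part, with norms
\[
\|\bw\|'_\rho=\|\bw^{\rm n}\|^{\rm n}_\rho+\kappa^{-1/3}\|\bw^{\rm f}\|^{\rm f}_\rho,\qquad \|\br\|_\rho=\|\br^{\rm n}\|^{\rm n}_\rho+\kappa^{-1/2}\|\br^{\rm f}\|^{\rm f}_\rho.
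\]
An operator is called tiny if its norm is tiny when $\rho$ is allowed to decrease by a fixed fraction of $j^{-5}$. With such a decrease, $\partial_\theta$, $R\partial_X$, and multiplication of near functions by $z$ or $|X|/R$ cost only $j^N$. Consequently:
\begin{itemize}
\item $\partial_X$ is tiny, and $\cT$ is tiny on far functions.
\item On near functions, multiplication by $\zeta^0$, $v^0$, $u^0-b$, $h^0/h_0-1$ or $1-\chi(2z/R)$ is tiny, and so is the commutator of $\cT$ with $h^0$.
\item On near functions, $I\partial_\theta$ is bounded by $C_0$, because $\omega(k)\ge1+|k|/8$. By \eqref{eq:transport}, the same holds for $\cQ^{\pm1}$, where in this section $\cQ$ is formed with $b$ and $I\partial_\theta$.
\end{itemize}
In particular, $\cL$ equals \eqref{eq:lin} on near functions, up to a tiny operator.

\begin{lemma}\label{lem:approxinv}
There is a linear map from residuals $\br$ to increments with $\phi|_{z=0}=0$ such that, for $\rho'=\rho-j^{-5}$,
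\[
\|\bw\|'_{\rho'}\le C\|\br\|_\rho,\qquad\|\cL\bw-\br\|_{\rho'}\le\tfrac14\|\br\|_\rho.
\]
\end{lemma}

\begin{proof}
We treat four types of residual, each normalized to have near or far norm one.

\emph{Thin residuals.} Let $\br$ be near and supported in $z\le3z_0$. Take
\[
\phi=\chi(z)\int_0^zh_0\,\cQ^{-1}r_1,\qquad \pi=-\int_z^\infty h_0r_2.
\]
Above $3z_0$ the function $\cQ^{-1}r_1$ decays on the scale $\eps$. Hence $\phi,\pi,\phi_x,\pi_x$ are tiny, $\bw$ is bounded by $C_0$, and $\cL\bw-\br$ is tiny.

\emph{Near harmonics with $k\neq0$.} Apply Lemma~\ref{lem:inverse} in the variable $\y$ to the data $\chi(2z/R)(\cQ^{-1}r_1,r_2)$, and multiply the solution by $\chi(2z/R)$. Conjugation by $e^{\rho z/j}$ adds to \eqref{eq:model} a term of relative size $O(1/(jk_0))$, which a Neumann series absorbs. So $\bw$ is bounded by $C_0C_*$. With $\cQ_*=\cQ_{b_*}$, we have, up to tiny terms,
\[
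\cL\bw-\br=\big((\cQ_*-\cQ)\cQ_*^{-1}\pi_\theta-\cW\pi_\theta,\ \ (\cQ_*-\cQ)\phi_\theta\big).
\]
Consider the region $z\ge2z_0$. There $\cW$ is tiny, and replacing $b$ by $b_*$ in $\cQ$ costs $C_0C_*\eta$ by \eqref{eq:head}. Replacing $I$ by $\int_{-\infty}^\tau$ then costs a tiny amount, since $\eps\ll z_0$ and $\phi_\theta$, $\cQ_*^{-1}\pi_\theta$ have $z$-derivatives bounded by $j^N$. The rest of the error is thin, and we remove it by the first step. What remains is at most $1/8$ if $\eta$ is small.

\emph{The near harmonic $k=0$.} Here $\cQ=1$. Take $\phi=\chi(2z/R)\int_0^zh_0r_1$ and $\pi=-\int_z^\infty h_0r_2$. Then $\phi_y$ is the sum of $r_1$, a tiny near function and a tiny far function. Also $\pi_y-r_2$ and $\pi_x$ are tiny near functions, and $\phi_x$ is a tiny far function. So the error is $O(j^N\kappa^{1/2})$ in $\|\cdot\|_{\rho'}$.

\emph{Far residuals.} On far functions $\cL$ is the operator of Lemma~\ref{lem:hodge} with $Z=\zeta^0$, minus $(\cW\pi_x,0)$, plus a tiny operator. That lemma bounds $R^{-1}\|\bw\|_{L^2}$ by $j^N$. We have $\partial_z(\phi_x,\pi_x)=\partial_x(h^0\phi_y,h^0\pi_y)$, and $\partial_x$ costs $j^N/R$. So the Sobolev inequality in $z$ bounds $(\phi_x,\pi_x)$ by $j^NR^{1/2}$ in $L^\infty_zL^2_x$, and Cauchy's estimate bounds it by $j^N$ in $L^\infty$. The system then bounds $(\phi_y,\pi_y)$ in $L^\infty$. Finally we add $\chi(z)\int_0^zh^0\cW\pi_x$ to $\phi$. This cancels $\cW\pi_x$ up to a tiny far error, because $\cW$ decays on the scale $\eps$ and $\zeta^0$ is tiny for $z\le2$. The resulting increment has far norm at most $j^N$, which suffices since $j^N\kappa^{-1/3}\ll\kappa^{-1/2}$.
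\end{proof}

\subsection{The approximate solution}

Let $\bar b$ interpolate continuously between $b_*$ for $z\le z_0$ and $b$ for $z\ge2z_0$, so that $|\bar b-b_*|\le\eta$. Apply Lemma~\ref{lem:design} to $\bar b$. Given $|\mu|\le a^{3/2}$, put $\alpha^\mu_1=a\alpha_1+\mu$, and $\alpha^\mu_l=a\alpha_l$ for $l\neq1$.

\begin{proposition}\label{prop:wave}
There is an increment with $\phi|_{z=0}=0$, continuous in $\mu$, such that $\|\bw\|'_{1/2}\le Ca$ and $\|\cF(\bw)\|_{1/2}\le2^{-j^4}$. The wall acceleration $G(\tau,\theta)=-\partial_\tau\pi_x^{\rm n}|_{z=X=0}$ satisfies
\begin{equation}\label{eq:G}
G=\Re\sum_l(-ik_lc_l)\,\alpha_l^\mu\,e^{ik_l(\theta-c_l\tau)}+O(Ca^2e^\tau)\qquad\text{in }C^3_\theta.
\end{equation}
\end{proposition}

\begin{proof}
Consider the increment
\[
\exp\Big(\frac{\cos\lambda X-1}{\lambda^2R^2}\Big)\chi(2z/R)\,\Re\sum_l\alpha^\mu_l\,(\phi_l,\pi_l)(\y)\,e^{ik_l(\theta-c_l\tau)}.
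\]
Its near norm is at most $Ca$. By \eqref{eq:drift}, on $z\ge\frac52z_0$ we may replace $I$ by $\int_{-\infty}^\tau$ at a tiny cost. So its image under $\cL$ is thin up to a tiny error. We remove the thin part as in Lemma~\ref{lem:approxinv}, which changes $\pi_x$ by a tiny amount, and call the result $\bw_0$.

Write $\cF=\cL+\cN$. The operator $\cN$ is made of analytic functions of $(\bw,g,\delta\zeta)$ vanishing to second order, and of $\cT$ or $(h^0)^{-1}\cT h^0$ applied to such functions. The coefficients are polynomials in $u^0,\zeta^0,\psi_x^0$. Split $\cN(\bw)$ into the near part $\cN(\bw)-\cN(\bw^{\rm f})$ and the far part $\cN(\bw^{\rm f})$. In the near part, up to tiny errors, the coefficients are bounded by $C_0$ and $\cT$ is the bounded operator $I\partial_\theta$. The far part is $O(j^N(\|\bw^{\rm f}\|^{\rm f})^2)$, and $j^N\kappa^{2/3}\ll\kappa^{1/2}$. Thus, for small arguments,
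\[
\|\cN(\bw)-\cN(\tilde\bw)\|_{\rho-j^{-5}}\le C_0\big(\|\bw\|'_\rho+\|\tilde\bw\|'_\rho\big)\|\bw-\tilde\bw\|'_\rho.
\]
In particular $\|\cF(\bw_0)\|_{3/4}\le Ca^2$.

Obtain $\bw_{n+1}$ from $\bw_n$ by subtracting the increment that Lemma~\ref{lem:approxinv} assigns to $\cF(\bw_n)$. Each step decreases $\rho$ by $2j^{-5}$ and multiplies the residual by at most $\frac14+Ca\le\frac12$. After $j^4$ steps we obtain $\bw$, with $\|\bw-\bw_0\|'_{1/2}\le Ca^2$. This gives \eqref{eq:G}.
\end{proof}

\section{Correction to an exact solution}\label{sec:exact}

We return to the single variable $x$. Let $\bw^{\rm a}$ correspond to the increment of Proposition~\ref{prop:wave} multiplied by $\chi(\tau/\Lambda)$. On the strip $|\Im x|\le2\beta+5+|\tau|/8$, a near function is bounded by $e^\tau$ times its norm. So the cutoff changes $\bw$ by $O(e^{-\Lambda})$, and on the strip $|\Im x|\le2\beta+4+|\tau|/8$ we have
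\begin{equation}\label{eq:res}
|\bw^{\rm a}|+|g|+|\delta\zeta|\le Ca,\qquad|\cF(\bw^{\rm a})|\le M^{-9},\qquad M:=e^{\Lambda/10}.
\end{equation}
From now on all increments and residuals vanish for $\tau\le-2\Lambda$.

\begin{proposition}\label{prop:exact}
There is an increment with $\cF(\bw)=0$ for which $(\bw,g,\delta\zeta)$ differs from its value for $\bw^{\rm a}$ by at most $e^{-\Lambda/2}$, in the sup norm on $|\Im x|<\frac12$ with Gevrey radius $\frac12$.
\end{proposition}

The correction does not satisfy $\phi|_{z=0}=0$, and this is the only source of changes in $U$. We first solve the equations above the active jets, and then continue the solution down to the wall.

\subsection{Newton's method and transport estimates}

Let $H=7s_{j-m}/\lambda$. By \eqref{eq:scales} and (H2), $H|h^0|\le16$. For $\frac12\le\rho\le1$ we use the domains
\begin{align*}
\text{outer:}&\quad|\Im x|<2\beta+2+\rho+|\tau|/8,&&\text{Gevrey radius }\rho,\\
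\text{inner:}&\quad|\Im x|<\rho+|\tau|/8+\beta z/H,\quad z\le2H,&&\text{Gevrey radius }\tfrac12.
\end{align*}
In each case $|\cdot|_\rho$ denotes the sup norm of a residual, or of $(\bw,g,\delta\zeta)$ for a correction. The maps $\cE$ considered below have Taylor remainders bounded by $M(\rho-\rho')^{-1}|\cdot|_\rho^2$ in $|\cdot|_{\rho'}$. Suppose that, for an absolute $N_0$,
\begin{equation}\label{eq:newton}
\begin{gathered}
\text{whenever }|\bw|_\rho\le M^{-1},\ \cE'(\bw)\text{ has a right inverse}\\
\text{of norm at most }M(\rho-\rho')^{-N_0}\text{ from }|\cdot|_\rho\text{ to }|\cdot|_{\rho'}.
\end{gathered}
\end{equation}
Then Newton's method, with $\rho_n=\frac12+2^{-n-1}$, gives residuals satisfying $\epsilon_{n+1}\le C_0^{n+1}M^3\epsilon_n^2$. If $\epsilon_0\le M^{-4}$, it converges to a zero of $\cE$ with $|\bw|_{1/2}\le C_0M\epsilon_0$.

To verify \eqref{eq:newton}, let $d$ be the smaller of $1$ and the distance of $x$ to the edge of the strip at fixed $(\tau,z)$. For $p=2,\infty$ put
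\[
\|f\|_p=\|e^{-\tau/40}d^2f\|_{L^p(|h^0|\,d\tau\,dz\,d\Re x\,d\Im x)}.
\]
Passing between these norms and $|\cdot|_\rho$ on a smaller domain will cost at most $e^{\Lambda/20}\lambda^{-N}\ll M$, times a power of $(\rho-\rho')^{-1}$.

\begin{lemma}\label{lem:transport}
Let $u$ be holomorphic with $|u|\le3$, and let $\Im u$, $u_x$ and $u_\tau$ be tiny. Then $I$, $\cT$, $(1+u\cT)^{-1}$ and $(1+\cT u)^{-1}$ are bounded by $C_0$ in $\|\cdot\|_2$ and $\|\cdot\|_\infty$, on both domains.
\end{lemma}

\begin{proof}
By Cauchy's estimate, $\|d\,f_x\|_p\le C_0\|f\|_p$. By \eqref{eq:transport}, it suffices to show that integration along the complex characteristics $\dot x=u$, $\dot z=\eps$ regains one power of $d$. Backward along a characteristic, the distance to the edge grows at rate at least $1/10$, and the measure changes by a factor close to $1$. The relevant kernel is $e^{-\sigma/40}d(\tau)^2d(\tau-\sigma)^{-3}$. Its integral in either variable is at most $C_0$, so Schur's test applies. The commutators with $\partial_\tau$ are tiny multiples of $\cT$.
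\end{proof}

\subsection{The outer problem}

Let $\bar u$ be the mollification in $z$, at scale $j$, of $u^0\mathbf 1_{\{R\le z\le1/(5\lambda)\}}$. For $z\ge6H/7$, only the terms with $i<j-m$ survive in the sum in (H2). They are supported in $2R\le z\le1/(8\lambda)$, and their slope is tiny. Hence
\[
|u^0-\bar u|\le C_0\eta\ \text{ for }z\ge6H/7,\qquad|\bar u_y|\le C_0/j,
\]
and $\bar u$ vanishes near both walls and wherever $\chi_*\ne1$. Put
\[
\bar\cS=1+\bar u\cT,\qquad\bar\cL\bw=(\bar\cS^2\phi_y+\pi_x,\ \pi_y-\bar\cS^2\phi_x).
\]
Let $\vartheta(z)\in[0,1]$ be a smooth cutoff, equal to $0$ for $z\le13H/14$ and to $1$ for $z\ge H$. On corrections with $\phi|_{z=0}=0$, consider
\[
\cE(\bw)=\vartheta\,\cF(\bw^{\rm a}+\bw)+(1-\vartheta)\bar\cL\bw.
\]
The operator $I$ moves supports in $z$ by at most $2\eps\Lambda\ll H$. Also $|\zeta|+|v|\le C_0\eta$ and $|g|\le Ca\le\eta$. So Lemma~\ref{lem:transport} gives $\cE'(\bw)=\bar\cL+O(C_0\eta)$ in both norms $\|\cdot\|_p$.

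Given $F$, solve the system of Lemma~\ref{lem:hodge} with $Z=0$ and data $\bar\cS^{-1}F$. Call the solution $(\tilde\phi,\tilde\pi)$, and set $\phi=\bar\cS^{-1}\tilde\phi$ and $\pi=\bar\cS\tilde\pi$. The boundary conditions are preserved, and
\[
\bar\cS\nabla\phi=\nabla\tilde\phi-(\nabla\bar u)I\phi_x,\qquad\nabla\pi=\bar\cS\nabla\tilde\pi+(\nabla\bar u)I\tilde\pi_x.
\]
Here $I\phi_x$ solves the transport equation in \eqref{eq:transport} with right-hand side $\tilde\phi_x$. Therefore $\|\bw\|_2\le C_0\|F\|_2$ and $\|\bar\cL\bw-F\|_2\le C_0j^{-1}\|F\|_2$. For small $\eta$, a Neumann series gives a right inverse of $\cE'(\bw)$ that is bounded by $C_0$ in $\|\cdot\|_2$.

Next we obtain sup bounds on a smaller domain. We use $\partial_z(\phi_x,\pi_x)=\partial_x(h^0\phi_y,h^0\pi_y)$, Sobolev's inequality in $z$ and $\tau$, and Cauchy's estimate in $x$. These bound $(\phi_x,\pi_x)$. The equation then reads
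\[
\big(\operatorname{diag}(\bar\cS^2,1)+O(C_0\eta)\big)(\phi_y,\pi_y)=\text{a bounded function}.
\]
The operator on the left is inverted by the same Neumann series in $\|\cdot\|_2$ and in $\|\cdot\|_\infty$. This bounds $(\phi_y,\pi_y)$, and \eqref{eq:xi} bounds $g$ and $\delta\zeta$. So \eqref{eq:newton} holds.

By \eqref{eq:res}, $\cE$ has a zero of size at most $C_0M^{-8}$. Adding it to $\bw^{\rm a}$, we obtain $\bw^{\rm o}$ such that $\cF(\bw^{\rm o})$ vanishes for $z\ge H$ and is bounded by $M^{-7}$ on the largest inner domain.

\subsection{The inner problem}

Now let $\cE(\bw)=\cF(\bw^{\rm o}+\bw)$, on corrections and residuals supported in the region $z\le H+\eps(\tau+2\Lambda)$. All operators involved preserve this support. We impose no condition on $\phi$ at $z=0$. The unknown is $\bff=(\phi_y,\pi_y)$, and
\[
(\phi_x,\pi_x)=-\cV\bff,\qquad\cV f=\int_z^\infty\partial_x(h^0f)\,dz'.
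\]
The strip widens at rate $\beta/H$ as $z$ increases, and $H|h^0|\le16$. So Cauchy's estimate gives
\begin{equation}\label{eq:V}
\|\cV f\|_\infty\le C_0\beta^{-1}\log\beta\;\|f\|_\infty.
\end{equation}
On the inner domain $\zeta^0$ and $v^0$ are tiny. By \eqref{eq:xi} and \eqref{eq:lin},
\[
\cE'(\bw)\bff=\big(\operatorname{diag}(\cQ,1)+O(Ca)\big)\bff-\mathcal B\cV\bff+\mathcal B'\eps^{-1}\cW\phi_x.
\]
Here $\cQ$ is formed with $u^0$, and $\mathcal B$ is bounded by $C_0$ in $\|\cdot\|_\infty$. The operator $\mathcal B'$ gives the dependence of $\cF$ on $g$. It is composed of multiplications and of $\cT$, and each of its terms contains a factor $u$ or $v$.

The last term is large, but it is supported in the newly injected layer $z\le\eps(\tau+2\Lambda)$. There $|u|+|v|\le Ca$, by \eqref{eq:drift} and \eqref{eq:res}, and $|h^0|\le2$. For functions supported in that layer, define
\[
\|f\|_{\rm s}=\eps\|f\|_\infty+\sup_{\tau,\ 0<\nu\le1}\nu\,e^{-\tau/40}\int\sup_{x:\,d\ge\nu}|f|\,dz.
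\]
A point with $d\ge\nu$, moved backward by $(\sigma,\eps\sigma)$ in $(\tau,z)$, has $d\ge\nu_\sigma:=\min(1,\nu+\sigma/10)$. Moreover $\int_0^\infty e^{-\sigma/40}\nu_\sigma^{-2}\,d\sigma\le C_0/\nu$. Using this, the substitution $z=\eps\sigma$ for $\cW$, and Cauchy's estimate, we obtain
\[
\|\cT f\|_{\rm s}\le C_0\|f\|_{\rm s},\qquad\|\eps^{-1}\cW f\|_{\rm s}\le C_0\|f\|_\infty,\qquad\|\cV f\|_\infty\le C_0\|f\|_{\rm s}.
\]
Thus $\mathcal B'$ and $\cQ-1$ are $O(Ca)$ in $\|\cdot\|_{\rm s}$. We seek $\bff=\bff^{\rm r}+\bff^{\rm s}$ with
\begin{align*}
\big(\operatorname{diag}(\cQ,1)+O(Ca)\big)\bff^{\rm r}-\mathcal B\cV(\bff^{\rm r}+\bff^{\rm s})&=F,\\
\big(\operatorname{diag}(\cQ,1)+O(Ca)\big)\bff^{\rm s}+\mathcal B'\eps^{-1}\cW\phi_x&=0.
\end{align*}
A Neumann series solves the second equation for $\bff^{\rm s}$, with $\|\bff^{\rm s}\|_{\rm s}\le Ca\|\bff^{\rm r}\|_\infty$. By \eqref{eq:V}, the first equation is then a perturbation of $\operatorname{diag}(\cQ,1)$ of size $C_0\beta^{-1}\log\beta+Ca$. This fixes $\beta$, and Lemma~\ref{lem:transport} gives $\|\bff^{\rm r}\|_\infty\le C_0\|F\|_\infty$.

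Since $\eps^{-1}\le\lambda^{-1}$, condition \eqref{eq:newton} follows. So $\cE$ has a zero of size at most $C_0M^{-6}$, and Proposition~\ref{prop:exact} is proved.

\section{Amplification of the jets}\label{sec:amplify}

Let $S_j$ be the solution given by Proposition~\ref{prop:exact}. We now choose $\mu$ and complete the proof of Proposition~\ref{prop:step}. In this section a quantity is \emph{negligible} if it is $O(j^N\kappa^{1/3})$.

\subsection{Particles near the wall}

For $|w|\le3$, let $\Xi_w$ solve
\[
\ddot\Xi=G(\tau,\Xi),\qquad \Xi(0)=0,\qquad\dot\Xi(0)=w,
\]
and put $\Phi(w)=\int_{-\infty}^0G(\tau,\Xi_w(\tau))\,d\tau$. By \eqref{eq:G}, $|\Xi_w-w\tau|+|\partial_w\Xi_w-\tau|\le Ca|\tau|$. Hence
\[
\Phi(w)=af(w)+\mu\Re\frac{c_1}{c_1-w}+O(Ca^2)\qquad\text{in }C^1[-3,3].
\]
Thus $\Phi(0)=\mu+O(Ca^2)$, and by continuity we can choose $|\mu|\le a^{3/2}$ with $\Phi(0)=0$. Then
\begin{equation}\label{eq:Phi}
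\Phi(w)=aw+O\big(\eta_1aw^2+Ca^{3/2}|w|\big).
\end{equation}

Consider the region $z\le z_0$, $|x|\le j^4$, $|\tau|\le2\Lambda$. Integrating $\partial_x\bw$ in $z$ shows that $\phi_x$ and $\pi_x-\pi_x|_{z=0}$ are negligible there. So are $\zeta$ and $v$. Fix $z\le z_0$, and put $w=b(z)$ and $\sigma=z/\eps$. On the line $\tau\mapsto z+\eps\tau$, we have $u^0=w$ up to a tiny error, by \eqref{eq:drift}. Along this line, the equation $\cF_1=0$ for $\delta u$ becomes
\begin{equation}\label{eq:burgers}
\delta u(\tau)=\int_{-\min(\sigma,2\Lambda)}^\tau\Big(G-\partial_x\big(w\,\delta u+\tfrac12\delta u^2\big)\Big)\,d\tau'+e,
\end{equation}
with $e$ negligible in $C^2_x$. So $w+\delta u-e$ solves Burgers' equation with force $G$, up to a negligible error. We follow the characteristic ending at $\tau=x=0$, and compare it with $\Xi$ by Gr\"onwall's inequality. The new velocity $w'=u(0,0,z)$ then satisfies
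\begin{equation}\label{eq:map}
w'=w+\int_{-\sigma}^0G(\tau,\Xi_{w'}(\tau))\,d\tau+\text{negligible}.
\end{equation}
Along the same characteristic, $\log(h/h_0)=-\int\partial_x\delta u\,d\tau$ up to a negligible error.

\emph{The inner jets.} Let $1\le l<m$, and let $z$ lie in the block $B_{j-l}$. Then $\sigma\gtrsim\kappa^{-1}$, so \eqref{eq:map} and \eqref{eq:Phi} give
\[
w'=Jw+O\big(C_0\eta_1aw^2+Ca^{3/2}|w|\big)+\text{negligible}.
\]
The quadratic term in \eqref{eq:burgers} is $O(Ca^2e^\tau)$ in $C^1_x$. Solving the linear part, we find
\begin{align*}
\log\frac h{h_0}&=\int_{-\infty}^0\tau\,G_\theta(\tau,w\tau)\,d\tau+O(Ca^2)\\
&=af'(w)+O(Ca^{3/2})=\log J+O\big(\eta_1a|w|+Ca^{3/2}\big).
\end{align*}
By $(\mathrm H_{j-1})$, $w$ equals $aJ^{l-1}\gamma^{-l}=(\gamma/J)^{m-l}$ times a number within $e_{l-1}$ of $b_*$. So the left-hand side of (H3) increases by at most $C_0\eta_1a(\gamma/J)^{m-l}+Ca^{3/2}$. This is at most $e_l-e_{l-1}$ if $C_1$ is a large absolute constant and $m$ is large.

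\emph{The new jet.} Let $z$ lie in $B_j$, so that $\sigma\lesssim\kappa^{-1}$. Then $w$ is tiny, and $h_0$ differs by a tiny amount from its wall value $U_{j-1}(0,0)$. By \eqref{eq:map} and \eqref{eq:G},
\[
w'=\int_{-\sigma}^0G(\tau,0)\,d\tau+O(Ca^2)=a\tilde f(\sigma)+O(Ca^{3/2}),\qquad|\log h|\le2\eta_1+Ca.
\]
Since $|\tilde f-b_*|\le\eta_1$, this is (H3) for $l=0$.

\subsection{The remaining hypotheses}

The increment $\bw^{\rm a}$ has $\phi_x=0$ at $z=0$. So \eqref{eq:flat} follows from Proposition~\ref{prop:exact}, and it gives the bound on $U$ in (H2).

In the units of stage $j$, the quantities in (H1) have norm at most $(j-1)^2$ for $S_{j-1}$. Their increments are bounded independently of $j$. For $\D h$ this follows from $\D\xi=-\phi_x$. Hence (H1) holds.

For (H2), first consider the region $|x|\le jR$, $z\le R$. There the background differs by a tiny amount from the shear flow described by (H3) for $S_{j-1}$. The increments of $u$, $v$, $\zeta$ and $\log h$ are $O(Ca)$. So (H2) holds there with room to spare, if we take $d_i$ from (H3) for $j-m\le i<j$, set $d_j=0$, and keep the older $d_i$. Outside this region the increments are negligible, and they are absorbed by the margin $\frac1{j-1}-\frac1j$.

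Finally, for $|\tau|\le2\Lambda$ the upper bound in \eqref{eq:size} follows from (H2) for $S_{j-1}$. The lower bound follows from \eqref{eq:head}, at $x=0$ and a height where $b_*=1$. Proposition~\ref{prop:step} is proved.

\section{Proof of main result}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We return to the original units, and let $T=s_{j_0}/4$ and $i_0=j_0-m$. Define
\begin{gather*}
u_*(z)=\sum_{i_0<i\le j_0}aW_iJ^{j_0-i}\,b_*(z/s_i),\\
\log h_*(z)=(\log J)\;\chi\Big(\frac z{\sqrt{s_{i_0}s_{i_0+1}}}\Big)\sum_{i_0<i<j_0}\Big(1-\chi\Big(\frac z{\sqrt{s_is_{i+1}}}\Big)\Big).
\end{gather*}
Let $S_{j_0}$ be the state with $\tilde Y=\int_0^zh_*(z'-t)\,dz'$, $u=u_*(z-t)$, $\psi=\int_0^zhu$ and $\pi=0$. On $[-T,0]$ it is a solution with $U=1$. At $t=-T$ it is a shear flow whose profile $u_0$ is compactly supported in $(0,1)$. It satisfies $(\mathrm H_{j_0})$ when $j_0$ is large: (H3) holds with error $\log J\le a$, and in (H2) we take $d_{j_0}=0$ and read the other $d_i$ from $u_*$.

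Proposition~\ref{prop:step} yields solutions $S_j$ for all $j>j_0$. For each $t<0$ the sequence is eventually constant. By Lemma~\ref{lem:state}, its limit is a smooth solution $\bu$ of \eqref{eq:euler} on $[-T,0)$.

Since $\log(1/s_j)\sim Aj^2$, the bounds \eqref{eq:flat} are summable for every $r$. So $U_j$ converges in $C^\infty([-T,0]\times\mathbb T)$ to a function $U$ of mean one, which is the injection speed of $\bu$. For fixed $r$, $\|U-1\|_{C^r}\to0$ as $j_0\to\infty$. Note that $U=1$ near $t=-T$. We extend $U-1$ to $t>0$ by Seeley's operator \cite{See}, which preserves the zero mean and is bounded on $C^r$.

For $-2j^3s_j\le t\le-2(j+1)^3s_{j+1}$, the solution coincides with $S_j$. By \eqref{eq:size}, $\log\|\bu(t)\|_{L^\infty}\sim j\log\gamma$ on this interval, while $|\log|t||\sim Aj^2$. This gives the stated rate, with $c=A^{-1/2}\log\gamma$.

Finally, the difference of two $C^1$ solutions vanishes on $\Gamma^+$ and is tangent to $\Gamma^-$, where its energy flux has the favorable sign. By Gr\"onwall's inequality the two solutions coincide. Hence no $C^1$ solution reaches the blow-up time. Translating time by $T$ completes the proof.
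\end{proof}

\appendix

\section{Proofs of Lemmas \ref{lem:design} and \ref{lem:inverse}}\label{app:shear}

\begin{proof}[Proof of Lemma~\ref{lem:design}]
\emph{Two branches of modes.} Modes correspond to decaying solutions of
\[
\big((b-c)^2\phi'\big)'=k^2(b-c)^2\phi,\qquad\phi(0)=0.
\]
First take $b=\mathbf 1_{[1,4]}$. The function $\varrho=\frac{(1-c)^2+c^2}{(1-c)^2-c^2}$ is a local coordinate near $c_0=\frac{1+i}2$, with $c=c_0-\varrho/2+O(\varrho^2)$. Matching $\phi$ and $(b-c)^2\phi'$ at $\y=1$ and $\y=4$ gives
\[
\varrho^2-(e^{-2k}-e^{-8k})\varrho-e^{-6k}=0.
\]
For large $\Re k$ the roots are $e^{-2k}(1+o(1))$ and $-e^{-4k}(1+o(1))$. Fix a large $K$ and put $r_K=\frac12e^{-2K}$. On the rectangle $|\Re k-K|<3$, $|\Im k|<5$ we obtain two simple holomorphic branches $c^\pm(k)$ satisfying, with room to spare,
\begin{equation}\label{eq:branches}
\big|c^+(k)-c_0+\tfrac12e^{-2k}\big|\le r_K/100,\qquad|c^-(k)-c_0|\le r_K/100.
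\end{equation}

Now let $|b|\le2$, with $b-\mathbf 1_{[1,4]}$ small in $L^1(0,5)$ and in $L^\infty(5,\infty)$. The decaying solution with $\phi(5)=1$ is obtained by a contraction on $(5,\infty)$ and is $O(e^{-\y})$. Its Cauchy data at $\y=0$ are holomorphic in $(k,c)$ and uniformly close to the unperturbed ones. By Rouch\'e's theorem, branches satisfying \eqref{eq:branches} persist, and $\pi(0)$ stays away from zero. We take for $b_*$ a smoothing of $\mathbf 1_{[1,4]}$, and then choose $\eta_0$ small.

\emph{Density.} Let $c^\pm$ be any holomorphic functions satisfying \eqref{eq:branches}. Consider the pairs
\[
\Re\Big[\alpha\Big(\frac c{c-w},\ e^{ikc\sigma}\Big)\Big]\in C^2[-3,3]\times C_0[0,\infty),
\]
with $\alpha\in\mathbb C$, $c=c^\pm(k)$, and rational $k\in(K-1,K+1)$. We claim that they span a dense subspace of the pairs whose two components agree at $0$.

Let $(\mu_1,-\mu_2)$ be a real functional that annihilates them. Put
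\[
F_1(c)=\Big\langle\mu_1,\frac c{c-w}\Big\rangle,\qquad F_2(\varsigma)=\int e^{i\varsigma\sigma}\,d\mu_2(\sigma).
\]
Both are holomorphic in the upper half-plane. By analytic continuation, $F_1(c^\pm(k))=F_2(kc^\pm(k))$ on the whole rectangle.

Let $|c-c_0|=r_K$. By \eqref{eq:branches} and Rouch\'e's theorem, $c=c^+(k)$ for some $k$ within $\frac12$ of the segment $\Re k=K$, $|\Im k|\le2$. By the same theorem, $k'c^-(k')=kc$ for some $k'$ with $|k'-k|\le1$. Hence $F_1(c)=F_1(c^-(k'))$, and $c^-(k')$ lies strictly inside the circle. The maximum principle shows that $F_1$ is constant, and then $F_2$ equals the same constant. By uniqueness of moments and of the Laplace transform, $\mu_1$ and $\mu_2$ are the same multiple of the Dirac mass at $0$. This proves the claim.

\emph{Conclusion.} We approximate the pairs $(w,-b_*)$, $(w,0)$ and $(1,e^{-\sigma})$. We then correct the first approximant by small multiples of the other two, so that $f(0)=0$ and $f'(0)=1$ hold exactly. By Montel's theorem, the set of functions satisfying \eqref{eq:branches} is compact, and a finite combination that works for one element works in a neighborhood of it. So finitely many rational wave numbers and bounded coefficients suffice for all $b$. These wave numbers lie in a common lattice $k_0\mathbb Z$.
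\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:inverse}]
If $b=0$, the functions $w_\pm=\phi\pm i\operatorname{sgn}(k)\pi$ solve
\[
w_\pm'\pm|k|w_\pm=F_1\pm i\operatorname{sgn}(k)F_2.
\]
Integrating $w_-$ from infinity, and $w_+$ from $w_+(0)=-w_-(0)$, gives the estimate with an absolute constant.

For small and for large $|k|$ we take $\omega=1+|k|/8$. Then $\cS=1+b_*\cT_0$ and $\cS^{-1}=1-ikb_*(\partial_\tau+ikb_*)^{-1}$ are bounded by $9$. For small $|k|$ we have $\cS^{\pm1}=1+O(k)$, and a Neumann series applies. For large $|k|$, the pair $(\cS\phi,\cS^{-1}\pi)$ must solve the system with $b=0$, plus zeroth-order terms with coefficients $\pm b_*'\cT_0\cS^{-1}$. These are bounded independently of $k$, so a Neumann series applies again.

It remains to treat $k$ in a compact subset of $(0,\infty)$; negative $k$ follow by conjugation. Take the Laplace transform in $\tau$, so that $\cQ_{b_*}=(1+ikb_*/\varsigma)^2$. Since $b_*$ has compact support, variation of constants gives a solution operator $\mathcal R(\varsigma)$ on $L^\infty(0,\infty)$. It is meromorphic in $\{\Re\varsigma>0\}\cup\{|\varsigma|>k\}$ and holomorphic at infinity. So it has finitely many poles in $\Re\varsigma\ge\frac12$.

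Choose $\omega$ in the open admissible interval so that the line $\Re\varsigma=\omega$ avoids these poles. The same choice works for nearby $k$, so by compactness the bounds below are uniform. The inverse transform along this line is $\mathcal R(\infty)\delta_0+\mathcal K(\tau)$. Closing the contour on either side of the line gives, for $\tau\ne0$ and some $\nu>0$,
\[
\|\partial_\tau^l\mathcal K(\tau)\|\le C^{l+1}e^{\omega\tau-\nu|\tau|}.
\]
We extend $F$ by zero to $\tau>0$ and convolve. Since $\cT_0$ is causal, this solves \eqref{eq:model} on $\tau\le0$. Finally, for $\tau<0$,
\[
\partial_\tau^l(\mathcal K*F)=\mathcal K*\partial_\tau^lF-\sum_{n<l}\partial_\tau^{l-1-n}\mathcal K(\tau)\,\partial_\tau^nF(0),
\]
and summation with the weights $(l!)^{-2}$ gives the estimate.
\end{proof}

\end{document}
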